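\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cross}{\operatorname{cr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Circ}{\mathbb S}
\newcommand{\defterm}[1]{\emph{#1}}

\title[The number of reduced plabic graphs]{The number of reduced plabic graphs with a given strand permutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reduced plabic graphs are dual to the minimal membranes of Lam and Postnikov, which generalize the tables of triangular-grid billiards. We prove that there is a constant $\gamma$ such that the top positroid cell of $\mathrm{Gr}(k,n)$ has $\gamma^{k(n-k)+o(n^2)}$ reduced plabic graphs for every $k$, and no cell has more than $\gamma^{\dim+o(n^2)}$. We also prove that the growth rate exists along every convergent sequence of strand permutations. The same results hold for maximal weakly separated collections and for pseudoline arrangements. In particular, if $B_n$ is the number of simple arrangements of $n$ pseudolines, then $n^{-2}\log B_n$ converges.
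\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}
Mark $n$ points counterclockwise on the boundary of a disk. A \defterm{plabic graph} is a graph drawn in the disk, up to isotopy, whose interior vertices are trivalent and colored black or white, and in which each marked point has degree at most one. A \defterm{strand} is a walk that turns left at white vertices and right at black vertices. The strand starting at the marked point $i$ ends at a marked point $\pi(i)$, where $\pi(i)=i$ if $i$ is isolated. We call $\pi$ the \defterm{strand permutation}. The graph is \defterm{reduced} if no plabic graph with the same strand permutation has fewer faces. Postnikov \cite{Post} introduced these graphs to parametrize the cells of the totally nonnegative Grassmannian. The top cell of $\mathrm{Gr}(k,n)$ corresponds to the permutation $\pi_{k,n}\colon i\mapsto i+k \pmod n$.

Defant and Jiradilok \cite{DJ} observed that the dual graph of a polygon in the triangular grid is a reduced plabic graph, whose strands are beams of light traveling in three directions. Zhu \cite{Zhu} proved their conjecture that the resulting permutation has at most $(n+2)/4$ cycles. Grid polygons are the simplest of the \defterm{minimal membranes} of Lam and Postnikov \cite{LP}, which are discrete minimal surfaces dual to reduced plabic graphs. Zhu suggested using the geometry of membranes to study plabic graphs in general, and asked what replaces the light beams beyond type $A_2$.

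A grid polygon is rigid: its permutation has only one reduced graph. Beyond type $A_2$ there can be very many, and Lam and Postnikov end their paper with the problem of their asymptotics when the boundary is dilated. We use beams traveling in arbitrarily many directions to compare three quantities:
\begin{itemize}
\item $\dim(\pi)$, the number of faces of a reduced graph minus one, which is the dimension of the corresponding cell;
\item $N(\pi)$, the number of reduced plabic graphs with strand permutation $\pi$; and
\item $W(\pi)$, the number of their \defterm{contracted forms}, obtained by contracting all edges that join two vertices of the same color.
\end{itemize}
We have $\dim(\pi_{k,n})=k(n-k)$. By Oh, Postnikov, and Speyer \cite{OPS}, $W(\pi_{k,n})$ is the number of maximal weakly separated collections of $k$-subsets of $[n]$, or equivalently of clusters consisting of Pl\"ucker coordinates. For $k=2$ it is a Catalan number. Our main result is that a single constant governs these numbers for all ratios $k/n$, and that top cells are extremal.

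\begin{theorem}\label{thm_main}
There is a constant $\gamma>1$ such that, uniformly over $\pi\in S_n$ and over $k$,
\[
N(\pi)\le \gamma^{\dim(\pi)+o(n^2)}\qquad\text{and}\qquad N(\pi_{k,n})=\gamma^{k(n-k)+o(n^2)}.
\]
The same holds for $W$, with its own constant.
\end{theorem}

The growth rate also exists for all other cells. Let $\Circ$ be a topological circle. A \defterm{permuton} is a finite measure on $\Circ\times\Circ$ whose two marginals are equal and have no atoms. Permutations $\pi_j$ of finite subsets of $\Circ$ \defterm{converge to $\mu$ at scales $t_j\to\infty$} if $t_j^{-1}\sum_i\delta_{(i,\pi_j(i))}\to\mu$ weakly.

\begin{theorem}\label{thm_limit}
There is a weakly continuous function $H$ on permutons such that
\[
t_j^{-2}\log N(\pi_j)\longrightarrow H(\mu)
\]
whenever $\pi_j$ converges to $\mu$ at scales $t_j$. The same holds for $W$, with its own function.
\end{theorem}

In particular, if $L$ is a unimodal loop of any type $A_{r-1}$ (see Section~\ref{sec_prelim}), then its dilation $tL$ bounds $\exp((H(\mu_L)+o(1))t^2)$ minimal membranes, for an explicit permuton $\mu_L$. For a dense class of loops, Theorem~\ref{thm_var} gives a variational formula for the rate and shows that a random membrane is close to a maximizer. We do not prove that the maximizer is unique, and we do not compute $\gamma$.

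The method applies to an older problem as well. Let $\tau$ be a perfect matching of $2n$ points on the circle, with $\cross(\tau)$ crossing pairs. An \defterm{arrangement} for $\tau$ joins the matched points by simple curves in the disk, such that any two meet at most once, transversally, and no three share a point. Let $A(\tau)$ count these up to isotopy. For the antipodal matching this is the number $B_n$ of simple arrangements of $n$ pseudolines. It is also the number of rhombus tilings of a regular $2n$-gon, and of commutation classes of reduced words for the longest element of $S_n$.

Knuth \cite{Knuth} gave explicit quadratic upper and lower bounds for $\log B_n$. After several improvements (see \cite{FV}), the results of \cite{CDFS,Dallant} give $0.2721\le n^{-2}\log_2B_n\le0.6496$ for large $n$. To our knowledge, it has been open whether this sequence converges.

\begin{theorem}\label{thm_lines}
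There is a constant $\beta>1$ such that $B_n=\beta^{\binom n2+o(n^2)}$. Furthermore, $A(\tau)\le\beta^{\cross(\tau)+o(n^2)}$ uniformly over matchings $\tau$ of $2n$ points, and Theorem~\ref{thm_limit} holds for $A$ on symmetric permutons.
\end{theorem}

Thus the boundary of the regular $2n$-gon costs no entropy as $n\to\infty$. This was predicted on heuristic and numerical grounds by Destainville, Widom, Mosseri, and Bailly \cite{DWMB}.

The idea of the proofs is as follows. A small part of a large membrane looks like a billiards table crossed by several families of parallel beams. We record their directions and densities as the normals and side lengths of a convex polygon $K$, and we attach an entropy $S(K)$ to it. By passing the beams through alternating layers of $K$ and its mirror image, we show that Steiner symmetrization cannot decrease $S$. Hence ellipses have the most entropy per face. We then construct a lens which has the permutation $\pi_{k,n}$ and in which $K$ is an ellipse at every point.

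The outline of our variational principle is that of Cohn, Kenyon, and Propp \cite{CKP} for domino tilings. Their gluing arguments use a scalar height function. Our height functions are vector-valued, and we use a continuity theorem for permutations instead. Layering is a standard device in the calculus of variations \cite{Morrey}. Cossarini \cite{Cos} developed a correspondence between curve arrangements and Finsler surfaces, and our lens is a deformation of the hemisphere, described by its distance functions in the manner of Burago and Ivanov \cite{BI}.

Section~\ref{sec_prelim} contains the continuity theorem and the facts about membranes that we need. We prove Theorem~\ref{thm_limit} in Section~\ref{sec_entropy}, Theorem~\ref{thm_main} in Section~\ref{sec_max}, and Theorem~\ref{thm_lines} in Section~\ref{sec_lines}. Section~\ref{sec_future} lists open problems.

\section{Preliminaries}\label{sec_prelim}
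In Sections~\ref{sec_prelim}--\ref{sec_max}, the arguments apply to both $N$ and $W$. We write them for $N$ and comment where $W$ needs attention. Let $\pi(G)$ be the strand permutation of $G$. We use two groups of known facts.

\begin{enumerate}
\item[(P1)] (\cite[Section 13]{Post}, \cite{Thurston,FWZ}.) A plabic graph is reduced if and only if no strand is closed, no strand uses an edge twice, and no two strands pass through two common edges in the same order. Every $\pi\in S_n$ has reduced graphs, and they are connected by local moves that preserve reducedness. We have $\dim(\pi)\le n^2/4$. If $\pi$ has no fixed points, its reduced graphs have $2\dim(\pi)-n$ interior vertices.

\item[(P2)] (\cite[Sections 6, 9, 11]{OPS}.) In a reduced graph, assign to each face the set $I$ of endpoints of the strands that have this face on their left. These sets have equal size, and for any two of them, $I\setminus J$ and $J\setminus I$ lie in disjoint cyclic intervals. The collection of sets determines the contracted form, and conversely. If $\zeta_1,\dots,\zeta_n$ are the vertices of a convex polygon in counterclockwise order, then $I\mapsto\sum_{i\in I}\zeta_i$ embeds the dual triangulation in the plane, preserving orientation. Two strands whose chords are disjoint and point the same way share no edge.
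\end{enumerate}

There are only $e^{O(m)}$ plane maps with $m$ edges \cite{Tutte}, so $\log N(\pi)=O(n^2)$. The number $N(\pi)$ is unchanged by inserting fixed points, by inverting $\pi$, and by rotating or reflecting the circle.

Let $G$ be reduced, and let $Q_1,\dots,Q_m$ be disks with disjoint interiors whose boundaries are transverse to $G$. (We always arrange transversality by a small perturbation.) By (P1), each restriction $G|_{Q_i}$ is reduced and can be replaced by any reduced graph with the same permutation. The replacement occupies a fixed region of the triangulation in (P2), so it can be recovered from the result. The same is true of contracted forms. Therefore
\begin{equation}\label{eq_glue}
N(\pi(G))\ge\prod_i N(\pi(G|_{Q_i})).
\end{equation}

We first show that a small change in $\pi$ has a small effect on $N(\pi)$. It is essential that the next bound is $o(n^2)$ whenever $d=o(n^2)$.

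\begin{lemma}\label{lem_swap}
Suppose $\pi'$ is obtained from $\pi\in S_n$ by $d$ multiplications, on either side, by transpositions of adjacent points. Let $m=d+n$. Then $|\dim(\pi)-\dim(\pi')|\le d$ and
\[
|\log N(\pi)-\log N(\pi')|=O\bigl(m\log(2+n^2/m)\bigr).
\]
\end{lemma}
\begin{proof}
Consider the strands of a reduced graph that start at $i$ and $i+1$; strands that end there are treated in the same way. There are two ways to exchange their destinations. We can attach a \defterm{bridge}, which is an edge between the boundary edges at $i$ and $i+1$, with ends colored so that both strands use it. (At an isolated point we first draw a short stub.) This adds one face. Alternatively, if the two strands share an edge, we can delete that edge. This removes one face. In either case we then suppress vertices of degree two.

The first operation shows that $\dim$ changes by at most one. Hence the second operation, when available, gives a reduced graph. When it is not available, the first gives a reduced graph by the criterion in (P1). Repeating this $d$ times defines a map $G\mapsto G'$ from reduced graphs for $\pi$ to reduced graphs for $\pi'$. By symmetry, it suffices to bound the size of its fibers.

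Include the boundary circle in each graph, so that all of them are connected plane maps. Form $G^+$ from $G$ by adding a stub at each isolated point and attaching all the bridges, each closer to the boundary than the last, while deleting nothing. Both $G$ and $G'$ arise from connected subgraphs of $G^+$ by suppressing vertices. The numbers of edges of the three maps differ by $O(m)$. Thus each of $G,G'$ is obtained from $G^+$ by deleting $O(m)$ edges without disconnecting it, and then contracting a forest of $O(m)$ edges.

To undo $q$ deletions in a connected map with $E$ edges, we insert $q$ noncrossing chords into its faces. They are specified by a multiset of $2q$ corners and a word of $2q$ parentheses, so there are at most $\binom{2E+2q}{2q}4^q$ possibilities. Undoing contractions is the same problem in the dual map. Once $G^+$ is known, we recover $G$ by naming $O(m)$ edges to delete or contract and giving the colors of the $O(m)$ affected vertices. Since $E=O(n^2+m)$, the number of choices is $\exp O(m\log(2+n^2/m))$.

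For $W$, choose one $G$ with each contracted form. In $G^+$, contract all edges whose ends have the same color and are untouched by the operations. The contracted forms of $G$ and $G'$ are obtained from this map by $O(m)$ deletions and contractions, so the same count applies.
\end{proof}

Say that $\pi_j$ \defterm{converges to $\mu$ off the diagonal} if every subsequence has a further subsequence converging, at the given scales, to a permuton that agrees with $\mu$ off the diagonal of $\Circ\times\Circ$.

\begin{theorem}\label{thm_cont}
If $\pi_j$ and $\pi_j'$ converge to $\mu$ off the diagonal at the same scales $t_j$, then
\[
\log N(\pi_j)-\log N(\pi_j')=o(t_j^2)\qquad\text{and}\qquad \dim(\pi_j)-\dim(\pi_j')=o(t_j^2).
\]
\end{theorem}
\begin{proof}
After passing to subsequences and inserting fixed points, we may assume that both sequences converge to the same permuton. Divide $\Circ$ into arcs of marginal mass less than $\delta$. Associate to each permutation the matrix counting its strands from the $p$th arc to the $q$th arc. For large $j$, the two matrices differ by at most $\delta t_j$ in total. Insert $O(\delta t_j)$ fixed points so that each arc contains equally many points for both permutations.

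Changing $O(\delta t_j)$ values of $\pi_j$ now makes the matrices equal. This takes $O(\delta t_j^2)$ adjacent transpositions. Two permutations with the same matrix differ by permuting sources and targets within the arcs, which takes $O(\delta t_j^2)$ more. Apply Lemma~\ref{lem_swap} and let $\delta\to0$.
\end{proof}

Every permuton $\mu$ is the limit at scale $t$ of a family $\pi_t$ indexed by all large real $t$. Indeed, the matrix of masses of pairs of arcs is a nonnegative combination of directed cycles, so we can round the coefficients and refine the arcs slowly. Let $H^+(\mu)$ and $H^-(\mu)$ be the upper and lower limits of $t^{-2}\log N(\pi_t)$. By Theorem~\ref{thm_cont}, they do not depend on the family. They are homogeneous of degree two. They are also continuous: if $\mu_j\to\mu$ and $H^\pm(\mu_j)$ stayed away from $H^\pm(\mu)$, then suitable large scales $t_j$ would give two sequences contradicting Theorem~\ref{thm_cont}.

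We call $\mu$ \defterm{regular} if $H^+(\mu)=H^-(\mu)$, and then write $H(\mu)$ for this value. Regular permutons form a closed set. Theorem~\ref{thm_limit} says that every permuton is regular.

We now turn to membranes, which we describe through their dual graphs.

\begin{definition}
A \defterm{membrane of type $A_{r-1}$} is a plabic graph without isolated points whose faces are labeled by vectors in $\Z^r$, subject to the following conditions. Adjacent labels differ by a root $e_a-e_b$. The labels around a white vertex have the form $y+e_a,y+e_b,y+e_c$, and those around a black vertex have the form $y-e_a,y-e_b,y-e_c$. The membrane is \defterm{positive} if at every vertex the indices $a<b<c$ occur in counterclockwise order.
\end{definition}

The labels of the boundary faces, read counterclockwise, form the \defterm{boundary loop} $L$. A membrane is \defterm{minimal} if it has the fewest interior vertices among membranes with its boundary loop. The dilation $tL$ repeats each step of $L$ exactly $t$ times.

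For $c\in[r]$ and $\ell\in\Z+\frac12$, the curves separating faces with $x_c>\ell$ from faces with $x_c<\ell$ are disjoint strands, with the larger labels on their left. We say that they have \defterm{index} $c$ and \defterm{level} $\ell$. Every strand arises in this way. Put
\[
\varphi_c(x)=\sum_{a=1}^r\bigl((a-c)\bmod r\bigr)x_a,\qquad \omega=\frac12\sum_{a<b}dx_a\wedge dx_b .
\]

\begin{lemma}\label{lem_pos}
In a positive membrane, assign to each edge the average of the two adjacent labels. Then $\varphi_c$ increases by at least $1/2$ at each step of a strand of index $c$. The integral of $\omega$ over the triangle of labels around each vertex is $1/4$, and the underlying plabic graph is reduced.
\end{lemma}
\begin{proof}
Suppose the indices at a vertex are $c,a,b$ in cyclic order. For either color, the strand of index $c$ changes the average by $(e_b-e_a)/2$. This proves the first claim, and shows that no strand is closed. On a triangle with indices $a<b<c$, the form $\omega$ restricts to $\frac12dx_a\wedge dx_b$, so its integral is $\pm1/4$ according to the orientation.

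Now take a reduced graph with the same permutation, and give its strands the same indices. This labels its faces with the same boundary loop, although some triangles may be degenerate. By Stokes' theorem the total integral of $\omega$ is unchanged, and each triangle contributes at most $1/4$. So the reduced graph has at least as many vertices, and hence faces, as the given one.
\end{proof}

A continuous map $g\colon\Circ\to\R^r$ with constant coordinate sum is \defterm{unimodal} if each coordinate weakly increases on one arc and weakly decreases on the complementary arc. For all but countably many $\ell$ in the range of $g_c$, the value $\ell$ is taken at exactly two points: $P_{c,\ell}$ on the decreasing arc and $P'_{c,\ell}$ on the increasing arc. Define
\[
\mu_g=\sum_c\int\delta_{(P_{c,\ell},P'_{c,\ell})}\,d\ell .
\]
This is a permuton, because $\sum_c dg_c=0$. It depends continuously on $g$ in the uniform norm. For a unimodal boundary loop $L$, there is at most one strand of each index and level, so $L$ determines the strand permutation $\pi_L$. The minimal membranes with boundary $L$ correspond to the reduced graphs for $\pi_L$ \cite[Theorem 23.6]{LP}, and $\pi_{tL}$ converges to $\mu_L$ at scale $t$.

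\begin{definition}
Positive membranes $G_t$ of a fixed type, with $t\to\infty$, are \defterm{drawn at scale $t$} on $\Omega\subset\R^2$ with \defterm{limit} $h\colon\Omega\to\R^r$ if the following hold:
\begin{enumerate}
\item the edges are polygonal paths of diameter $O(1/t)$;
\item each disk of radius $1/t$ meets $O(1)$ of their segments; and
\item the label $x_t(p)$ of the face containing $p$ satisfies $x_t/t\to h$ uniformly, and $h$ is Lipschitz.
\end{enumerate}
\end{definition}

The next lemma says that strands behave like beams following the level curves of $h$.

\begin{lemma}\label{lem_beams}
Let $G_t$ be drawn at scale $t$ on a convex body $\Omega$ with limit $h$, and suppose $g=h|_{\partial\Omega}$ is unimodal. Then $\pi(G_t)$ converges to $\mu_g$ off the diagonal.
\end{lemma}
\begin{proof}
A boundary arc of length $s$ contains $O(st+1)$ marked points, so subsequential limits exist and are permutons.

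Fix $\delta>0$. We claim that for large $t$, two sufficiently short boundary arcs $X,Y$ at distance at least $\delta$ are joined by at most one strand of each index $c$ and level. Along such a strand, $\varphi_c(x_t/t)$ increases by at least a constant multiple of $\delta$, by Lemma~\ref{lem_pos}. Since $\varphi_c\circ h$ is nearly constant on $X$ and on $Y$, all these strands run in the same direction, say from $X$ to $Y$. Suppose two have the same level. Sources and targets of that level alternate around the boundary, so the part of $X$ between the two strands contains more targets than sources. A third strand of that level must then run between them from $Y$ to $X$, a contradiction.

Let $f$ be a continuous function on $\partial\Omega\times\partial\Omega$ vanishing near the diagonal. Let $\Phi_{t,c}(\ell)$ be the sum of $f$ over the strands of index $c$ and level $\lfloor t\ell\rfloor+\frac12$. By the claim, these functions are uniformly bounded, and their supports are bounded as well. For almost every $\ell$ in the range of $g_c$, the ends of these strands approach $P_{c,\ell}$ and $P'_{c,\ell}$, and there is one more source than target near $P_{c,\ell}$. The claim then shows that exactly one strand joins the two neighborhoods, so $\Phi_{t,c}(\ell)\to f(P_{c,\ell},P'_{c,\ell})$. Outside the range, $\Phi_{t,c}(\ell)$ is eventually zero. Integrating over $\ell$ and summing over $c$ proves the lemma.
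\end{proof}

Call a smooth map $h$ to $\{x\in\R^r:\sum x_c=0\}$ \defterm{admissible} if at each point the gradients $\nabla h_1,\dots,\nabla h_r$ are nonzero and have distinct directions, in counterclockwise order. We can round such a map to a membrane. Near each vertex, the construction resembles the soliton graphs of Kodama and Williams \cite{KW}.

\begin{lemma}\label{lem_round}
If $h$ is admissible near a convex body $\Omega$, then there are positive membranes drawn at scale $t$ on $\Omega$, for all large $t$, with $x_t=th+O(1)$.
\end{lemma}
\begin{proof}
For $c\in[r]$ and $\ell\in\Z+\frac12$, let $f_{c,\ell}$ be the piecewise linear interpolant of $(th_c-\ell)/|\nabla h_c|$ on a triangular grid of mesh $1/t$, plus a small generic constant. These functions strictly decrease with $\ell$. Given a generic point $p$ and a threshold $\lambda$, let $x_c$ be the integer such that $f_{c,\ell}(p)>\lambda$ exactly when $\ell<x_c$. As $\lambda$ decreases, $\sum_cx_c$ increases in unit steps. Let $x_t(p)$ be the vector obtained when the sum is zero. Since $\sum_c h_c=0$, this happens for $\lambda=O(1)$, and $x_t=th+O(1)$.

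Only $O(1)$ of the functions come near the threshold on a disk of radius $1/t$. Their gradients are $t\nu_c+O(1)$, where $\nu_c=\nabla h_c/|\nabla h_c|$. The label changes by a root along the polygonal curves where two functions tie at the threshold. By genericity, at most three functions tie at any point.

Near a triple tie with indices $a,b,c$, either only the largest function is above the threshold or only the smallest is below it. The labels are $y+e_a,y+e_b,y+e_c$ in the first case and $y-e_a,y-e_b,y-e_c$ in the second. In both cases, their cyclic order is the orientation of the triangle $\nu_a\nu_b\nu_c$. The points $\nu_1,\dots,\nu_r$ lie counterclockwise on the unit circle, so the membrane is positive. Finally, $h$ is an immersion and varies by $O(1/t)$ along each edge, so the edges have diameter $O(1/t)$.
\end{proof}

\section{The entropy of a permuton}\label{sec_entropy}
In this section, we prove Theorem~\ref{thm_limit}. We begin with straight beams, and then cut a general membrane into small squares in which the beams are nearly straight.

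Let $K$ be a convex polygon. For each side of $K$, send a family of parallel beams across the unit square $\square$ in the direction of the outer normal, with density equal to the length of the side. Recording where the beams enter and leave gives a permuton $\mu_K$ on $\partial\square$. If $h$ is linear and its gradients are the counterclockwise side vectors of $K$, then $\mu_K=\mu_{h|\partial\square}$. An equilateral triangle $K$ gives the beams of triangular-grid billiards.

Using the surface area measure in place of the side lengths, we define $\mu_K$ for every compact convex set $K\subset\R^2$. This measure is weakly continuous in the Hausdorff metric \cite[Section 4.2]{Schneider}, and hence so is $\mu_K$.

\begin{lemma}\label{lem_flat}
Every $\mu_K$ is regular. Thus $S(K):=H(\mu_K)$ is a continuous nonnegative function of $K$.
\end{lemma}
\begin{proof}
By continuity, we may assume that $K$ is a polygon with nonempty interior. Round the corresponding linear map $h$ by Lemma~\ref{lem_round} to obtain membranes $G_t$ on $\square$. Their permutations converge to $\mu_K$ off the diagonal by Lemma~\ref{lem_beams}.

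Choose scales $s_j\to\infty$ along which $H^+(\mu_K)$ is attained. Pack $\lfloor t/s_j\rfloor^2$ squares $Q$ of side $s_j/t$ into $\square$. After rescaling $Q$ and translating the labels, $G_t|_Q$ is drawn at scale $s_j$ with labels $s_jh+O(1)$. All the constants are independent of $t$ and $Q$. Lemma~\ref{lem_beams} and Theorem~\ref{thm_cont} give
\[
\log N(\pi(G_t|_Q))=(H^+(\mu_K)+o(1))s_j^2
\]
as $j\to\infty$, uniformly in $t$ and $Q$. Apply \eqref{eq_glue}, let $t\to\infty$, and then let $j\to\infty$. This yields $H^-(\mu_K)\ge H^+(\mu_K)$.
\end{proof}

Let $h\colon\Omega\to\R^r$ be Lipschitz with constant coordinate sum. At a point $p$ of differentiability, the vectors $\nabla h_c(p)$ sum to zero. Sorted by direction, they are the counterclockwise side vectors of a possibly degenerate convex polygon $K_h(p)$. Define
\[
\Ent(h)=\int_\Omega S(K_h(p))\,dp .
\]

\begin{proposition}\label{prop_windows}
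Let $G_t$ be drawn at scale $t$ on a bounded open set $\Omega$ with limit $h$. Let $\mathcal Q_\rho$ be the set of closed squares of the grid $\rho\Z^2$ that lie in $\Omega$. Then
\[
\lim_{\rho\to0}\ \limsup_{t\to\infty}\ \Bigl|\,t^{-2}\sum_{Q\in\mathcal Q_\rho}\log N(\pi(G_t|_Q))-\Ent(h)\Bigr|=0.
\]
The family $G_t$ may depend on $\rho$, provided that $h$ and the constants of the drawing do not.
\end{proposition}
\begin{proof}
For $p\in Q\in\mathcal Q_\rho$, let
\[
E_\rho(p)=\limsup_{t\to\infty}\bigl|(\rho t)^{-2}\log N(\pi(G_t|_Q))-S(K_h(p))\bigr|.
\]
These functions are uniformly bounded, since $G_t|_Q$ has $O(\rho t)$ marked points. Suppose $h$ is differentiable at $p$. Take any $\rho_j\to0$ and any $t_j$ large enough in terms of $\rho_j$. Rescale the square containing $p$ to $\square$ and translate the labels. The resulting membranes are drawn at scale $\rho_jt_j$, and their limit is the derivative of $h$ at $p$. Lemmas~\ref{lem_beams} and~\ref{lem_flat} show that $E_{\rho_j}(p)\to0$. The result follows from Rademacher's theorem and dominated convergence.
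\end{proof}

To count all the graphs with a given permutation, we need to draw all of them. Call a loop \defterm{sorted} if its steps are $e_{a_1}-e_{b_1},\dots,e_{a_n}-e_{b_n}$ with $a_1\le\dots\le a_n$. Sorted loops are unimodal. Fix a sorted loop $L$ with $r\ge3$, let $\zeta_1,\dots,\zeta_r$ be the vertices of a regular $r$-gon in counterclockwise order, and put $\Pi(x)=\sum_cx_c\zeta_c$. Let $\Omega$ be the open set of points around which the polygon $\Pi(L)$ has nonzero winding number.

Let $G$ be a reduced graph for $\pi_{tL}$. Strands of equal index have disjoint chords pointing the same way, so they share no edge. Their endpoints are consecutive, and the indices occur in order. Hence (P2) shows that the membrane with graph $G$ and boundary $tL$ is positive.

Projecting its triangles of labels by $\Pi$ is a limit of the embeddings in (P2). The projected triangles are therefore positively oriented with disjoint interiors, and none is degenerate. Away from the boundary curve, the projection is a branched covering of degree at most one. Thus, after scaling by $1/t$, it is a homeomorphism over $\Omega$. Its inverse is a piecewise linear \defterm{height function} $h_G\colon\Omega\to\R^r$. We draw $G$ by joining the centroid of each triangle to the midpoints of its sides. Since the triangles have finitely many shapes, this drawing satisfies conditions (1) and (2) at scale $t$.

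Let $\mathcal C$ be the closed cone of vectors in $\R^r$ that have sum zero and at most two cyclic sign changes. By (P2), the difference of any two labels lies in $\mathcal C$. The map $\Pi$ has no nontrivial zero on $\mathcal C$, because disjoint cyclic intervals of the $\zeta_c$ have disjoint convex hulls. By compactness, $|z|\le C|\Pi(z)|$ on $\mathcal C$ for some constant $C$. So $h_G$ is within $O(1/t)$ of a $C$-Lipschitz function, and every sequence of height functions with $t\to\infty$ has a uniformly convergent subsequence. We call the limits the \defterm{shapes} of $L$.

\begin{theorem}\label{thm_var}
If $L$ is sorted, then $\mu_L$ is regular and
\[
H(\mu_L)=\max\{\Ent(h): h\text{ is a shape of }L\}.
\]
For each $\delta>0$, there is an $\eta>0$ such that for large $t$, all but a fraction $e^{-\eta t^2}$ of the minimal membranes with boundary $tL$ have height function within $\delta$ of a maximizer.
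\end{theorem}
\begin{proof}
Let $h$ be a shape, obtained from membranes $G_j$ with boundary $t_jL$. We can dilate a positive membrane by an integer $m$, subdividing each triangle into $m^2$ triangles as in the triangular grid. The result is positive, and hence reduced, and it has the same height function. Given $t$, choose $j=j(t)\to\infty$ with $t_j=o(t)$ and dilate $G_j$ by $\lfloor t/t_j\rfloor$. This gives membranes drawn at every large scale $t$, with limit $h$, whose permutations converge to $\mu_L$. By \eqref{eq_glue} and Proposition~\ref{prop_windows},
\begin{equation}\label{eq_lower}
H^-(\mu_L)\ge\Ent(h).
\end{equation}

Next, let $\mathcal G_j$ be sets of reduced graphs for $\pi_{t_jL}$ such that $t_j^{-2}\log|\mathcal G_j|$ converges to some $R\ge0$. (For $W$, take at most one graph with each contracted form.) A bounded family of $C$-Lipschitz functions has a finite net of every precision. By the pigeonhole principle and a diagonal argument, we may pass to a subsequence and shrink the sets, without changing $R$, so that all their height functions converge uniformly to one shape $h$. We claim that $R\le\Ent(h)$.

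Fix $\rho$. The part of a graph outside the squares of $\mathcal Q_\rho$ lies within $O(\rho)$ of the polygon $\Pi(L)$, so it has $O(\rho t_j^2)$ edges for large $j$. Counting plane maps, there are $\exp O(\rho t_j^2)$ possibilities for this part together with its attachment to the grid. There are $\exp O_\rho(t_j\log t_j)$ possibilities for the permutations of the squares. Given these data, the graph is determined by its restrictions to the squares, and its contracted form is determined by theirs. Therefore
\[
\log|\mathcal G_j|\le O(\rho t_j^2)+\max_{G\in\mathcal G_j}\sum_{Q\in\mathcal Q_\rho}\log N(\pi(G|_Q)).
\]
Proposition~\ref{prop_windows}, applied to the maximizing graphs, proves the claim.

Take all the graphs, along scales attaining $H^+(\mu_L)$. We obtain a shape with $H^+(\mu_L)\le\Ent(h)$, which together with \eqref{eq_lower} proves the formula. If the last assertion failed, the graphs at distance at least $\delta$ from the maximizers would have growth rate $H(\mu_L)$ along a subsequence. The claim would then produce a maximizer at distance at least $\delta$ from every maximizer.
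\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_limit}]
Let $\mu$ be a permuton. We may discard its mass on the diagonal. Divide $\Circ$ into short arcs. Approximate the masses of the pairs of distinct arcs by a multiple of a nonnegative integer matrix $(m_{pq})$ with zero diagonal, whose $p$th row sum equals its $p$th column sum for every $p$.

Introduce one index for each pair $(p,q)$, with $m_{pq}$ sources in arc $p$ and $m_{pq}$ targets in arc $q$. Within arc $p$, list the sources in order of $q$. Within arc $q$, list the targets in order of $p$. Number the indices in the order of their targets. To a point that is a target of index $a$ and a source of index $b$, assign the step $e_a-e_b$. This defines a sorted loop $L$, and a multiple of $\mu_L$ approximates $\mu$. Thus $\mu$ is a limit of regular permutons, so it is regular.
\end{proof}

The same argument applies to the dimension. If a positive membrane with boundary $L$ has $v$ interior vertices, dilation shows that $\dim(\pi_{tL})=vt^2/2+O(t)$. By Theorem~\ref{thm_cont} and the approximation above, $t_j^{-2}\dim(\pi_j)$ converges to a continuous function $D(\mu)$ whenever $\pi_j$ converges to $\mu$ at scales $t_j$.

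\begin{lemma}\label{lem_area}
If $h$ is a shape of a sorted loop $L$, then $\int_\Omega\area(K_h(p))\,dp\le D(\mu_L)/2$.
\end{lemma}
\begin{proof}
All differences $h(p)-h(p')$ lie in $\mathcal C$, and hence so do all directional derivatives. Consider the closed polygon with side vectors $\nabla h_1(p),\dots,\nabla h_r(p)$ in this order. Every linear function is unimodal along it, so it is convex and traversed once. By the shoelace formula, $h^*\omega=\pm\area(K_h(p))\,dp$.

By Lemma~\ref{lem_pos}, the forms $h_G^*\omega$ are nonnegative and have integral $v/4=D(\mu_L)/2$. Jacobians converge weakly under uniform convergence with bounded gradients. So $h^*\omega$ is nonnegative and has integral at most $D(\mu_L)/2$.
\end{proof}

\section{The maximum entropy}\label{sec_max}
In this section, we prove Theorem~\ref{thm_main}. Combining Lemmas~\ref{lem_beams} and~\ref{lem_round} with \eqref{eq_glue} and Proposition~\ref{prop_windows} gives our main tool: if $h$ is admissible near a convex body $\Omega$ and unimodal on $\partial\Omega$, then
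\begin{equation}\label{eq_tool}
H(\mu_{h|\partial\Omega})\ge\int_\Omega S(K_h(p))\,dp .
\end{equation}
Although we cannot compute $S$, this inequality is enough to find where it is largest. Let $\sigma$ be the value of $S$ on a disk of area one.

\begin{theorem}\label{thm_iso}
For every compact convex set $K$, we have $S(K)\le\sigma\area(K)$. Equality holds for ellipses.
\end{theorem}
\begin{proof}
We first show that
\begin{equation}\label{eq_affine}
S(MK)=|\det M|\,S(K)\qquad\text{for all }M\in\mathrm{GL}_2(\R).
\end{equation}
Let $K$ be a polygon with linear map $h$, and apply \eqref{eq_tool} on the parallelogram $M\square$. The boundary values are those of $h\circ M$ on $\square$, possibly read in reverse, and $K_{h\circ M}=\operatorname{sgn}(\det M)M^{\mathsf T}K$. Hence $S(\operatorname{sgn}(\det M)M^{\mathsf T}K)\ge|\det M|S(K)$. As $M$ is arbitrary, this gives one inequality in \eqref{eq_affine}. The inverse matrix gives the other, and continuity extends the result to all $K$. In particular, \eqref{eq_tool} is an equality for linear maps on parallelograms.

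Write $K$ as the region between the graphs of two functions $f_-\le f_+$. Its Steiner symmetral $\overline K$ is the region between the graphs of $\pm(f_+-f_-)/2$. We claim that $S(\overline K)\ge S(K)$. Approximate $K$ by a strictly convex body and inscribe a polygon in it. By continuity, we may thus assume that $K$ is a polygon without vertical sides whose upper and lower vertices have the same abscissas.

Let $K'$ be the reflection of $K$ in the horizontal axis. Starting from the leftmost vertices, write the counterclockwise side vectors of $K$ and $K'$ as $(a_c,b_c)$ and $(a_c,b'_c)$. The first coordinates agree by our assumption. For $0\le\lambda\le1$, the vectors $(a_c,\lambda b_c+(1-\lambda)b'_c)$ still have distinct directions in counterclockwise order, because the slopes remain strictly monotone along the lower chain and along the upper chain. For $\lambda=1/2$, they are the sides of $\overline K$.

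Fix $\eta>0$. Choose a smooth periodic function $\lambda\colon\R\to[0,1]$ with mean $1/2$ that takes each of the values $0$ and $1$ on a fraction at least $1/2-\eta$ of its period. Define
\[
h^{(m)}_c(p_1,p_2)=a_cp_1+\int_0^{p_2}\bigl(\lambda(ms)b_c+(1-\lambda(ms))b'_c\bigr)\,ds .
\]
This map is admissible. Let $\Omega$ be a parallelogram with sides $(1,0)$ and $(1,\delta)$. For small $\delta$, independent of $m$, the derivative of $h_c^{(m)}$ in both directions has the sign of $a_c$. So $h^{(m)}$ is unimodal on $\partial\Omega$.

As $m\to\infty$, the maps $h^{(m)}$ converge uniformly to the linear map of $\overline K$. The left side of \eqref{eq_tool} therefore tends to $\area(\Omega)S(\overline K)$. On an asymptotic fraction at least $1-2\eta$ of $\Omega$, the polygon of $h^{(m)}$ is $K$ or $K'$, and $S(K')=S(K)$ by \eqref{eq_affine}. Hence $S(\overline K)\ge(1-2\eta)S(K)$, which proves the claim.

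By \eqref{eq_affine}, the claim holds for symmetrization in every direction. Any convex body can be brought arbitrarily close to a disk of the same area by Steiner symmetrizations \cite[Section 10.3]{Schneider}. The theorem follows from the continuity of $S$ and \eqref{eq_affine}.
\end{proof}

It remains to build a table on which the bound is attained everywhere. For $0<\kappa<1$, let $\mu_\kappa$ be the uniform probability measure on the pairs $(\theta,\theta+2\pi\kappa)$ of points of the unit circle. It is the limit of $\pi_{k,n}$ at scale $n$ when $k/n\to\kappa$.

For $\kappa=1/2$, the natural candidate is the hemisphere, where all geodesics from a boundary point meet again at the opposite point. The function $u$ below is $\pi/2$ minus the distance to a boundary point of the hemisphere. We obtain the other values of $\kappa$ by shearing its graph.

\begin{proposition}\label{prop_lens}
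We have $H(\mu_\kappa)\ge\sigma\kappa(1-\kappa)/2$.
\end{proposition}
\begin{proof}
Put $\varepsilon=1-2\kappa$ and $e(\alpha)=(\cos\alpha,\sin\alpha)$. For $|p|\le1$, let $u(p,\alpha)=\arcsin\langle p,e(\alpha)\rangle$. This function is $1$-Lipschitz in $\alpha$, so the equation
\[
U\bigl(p,\ \alpha-\varepsilon u(p,\alpha)\bigr)=u(p,\alpha)
\]
defines a continuous function $U(p,\theta)$ that is $2\pi$-periodic in $\theta$. It is smooth for $|p|<1$. There, with $s=\langle p,e'(\alpha)\rangle$, we have
\[
T:=\partial_\alpha u=\frac{s}{\sqrt{1-|p|^2+s^2}},\qquad
\partial_\theta U=\frac{T}{1-\varepsilon T},\qquad
\nabla_pU=\frac{e(\alpha)}{\sqrt{1-\langle p,e(\alpha)\rangle^2}-\varepsilon s}.
\]
The construction commutes with rotations, so take $p=(\rho,0)$. As $\theta$ goes around the circle, $\xi=\nabla_pU$ travels once counterclockwise around the curve
\[
(1-\rho^2)\xi_1^2+\xi_2^2=(1-\varepsilon\rho\,\xi_2)^2 .
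\]
This curve bounds an ellipse $E_p$ of area $\pi(1-\rho^2)^{-1/2}(1-\varepsilon^2\rho^2)^{-3/2}$. Hence
\begin{equation}\label{eq_integral}
\int_{|p|<1}\area(E_p)\,dp=\pi^2\int_0^1\frac{dz}{(1-z)^{1/2}(1-\varepsilon^2z)^{3/2}}=\frac{2\pi^2}{1-\varepsilon^2}=\frac{\pi^2}{2\kappa(1-\kappa)} .
\end{equation}

Let $\Lambda=\kappa(1-\kappa)/\pi$. For large $r$, put $\theta_c=2\pi c/r$ and
\[
h_c(p)=\Lambda\bigl(U(p,\theta_c)-U(p,\theta_{c-1})\bigr)\qquad(c\in[r]).
\]
The gradients are the sides of an $r$-gon inscribed in $\Lambda E_p$. So $h$ is admissible on the open disk, and $K_h(p)\to\Lambda E_p$ up to translation as $r\to\infty$.

We check that $h$ is unimodal on each circle $|p|=\rho$ with $0<\rho<1$. The derivative $\partial_\theta U$ is a strictly increasing function of $s$. As a function of $\theta$, it therefore strictly increases on one arc and strictly decreases on the other. By rotational symmetry, $h_c$ is a multiple of the integral of this function over an interval of length $2\pi/r$ that moves as $p$ rotates. The derivative of this integral vanishes only when the interval is a superlevel set or a sublevel set. Each happens once, so $h_c$ is unimodal.

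When $|p|=1$, the function $u(p,\cdot)$ has slope $1$ on half of the circle and slope $-1$ on the other half. Thus $\Lambda\,\partial_\theta U$ equals $(1-\kappa)/(2\pi)$ on an arc $J_p$ of length $2\pi\kappa$, which rotates with $p$, and equals $-\kappa/(2\pi)$ elsewhere. The boundary loop $g^{(r)}$ of $h$ is therefore
\[
g^{(r)}_c(p)=\frac{|[\theta_{c-1},\theta_c]\cap J_p|}{2\pi}-\frac\kappa r .
\]
This coordinate rises by $1/r$ along one arc of length $2\pi/r$, and falls along the arc that comes $2\pi\kappa$ later. So $\mu_{g^{(r)}}$ converges to $\mu_\kappa$ with its two coordinates exchanged, which has the same value of $H$.

Apply \eqref{eq_tool} on the disk $|p|\le\rho$, let $\rho\to1$, and then let $r\to\infty$. The continuity of $H$ and $S$, Fatou's lemma, Theorem~\ref{thm_iso}, and \eqref{eq_integral} give
\[
H(\mu_\kappa)\ge\int_{|p|<1}S(\Lambda E_p)\,dp=\sigma\Lambda^2\frac{\pi^2}{2\kappa(1-\kappa)}=\frac{\sigma\kappa(1-\kappa)}2 .\qedhere
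\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $\gamma=e^{\sigma/2}$. For a sorted loop $L$, Theorem~\ref{thm_var}, Theorem~\ref{thm_iso}, and Lemma~\ref{lem_area} give $H(\mu_L)\le D(\mu_L)\log\gamma$. By approximation, $H(\mu)\le D(\mu)\log\gamma$ for every permuton. If we space the marked points equally, every sequence of permutations $\pi\in S_n$ with $n\to\infty$ has a subsequence that converges at scale $n$. The uniform upper bound follows.

For $\pi_{k,n}$, we may likewise assume that $k/n\to\kappa$. If $0<\kappa<1$, Proposition~\ref{prop_lens} gives the matching lower bound. Otherwise $k(n-k)=o(n^2)$ and the lower bound is trivial.

Finally, take an arrangement of $n$ pseudolines and replace each crossing by a small square with alternately colored vertices. Strands pass straight through these squares, so by (P1) we obtain a reduced graph for $\pi_{n,2n}$. Each square has two colorings, which give it two sets in (P2) that cannot belong to the same collection. Thus $N(\pi_{n,2n})\ge W(\pi_{n,2n})\ge2^{\binom n2}$, and both constants are at least $\sqrt2$.
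\end{proof}

Random lozenge tilings of a hexagon have frozen corners. In contrast, every large part of a random graph for the top cell has the maximum entropy. For example, such a graph contains no grid polygon of linear perimeter and quadratic area.

\begin{corollary}
Fix $C,\eta>0$, and let $G$ be a uniformly random reduced plabic graph for $\pi_{k,n}$. With probability at least $1-e^{-\eta n^2+o(n^2)}$, every disk whose boundary crosses $G$ at most $Cn$ times cuts out a graph whose permutation $\tau$ satisfies $\log N(\tau)\ge\dim(\tau)\log\gamma-\eta n^2$.
\end{corollary}
\begin{proof}
A face at distance $R$ from the boundary in the dual triangulation is surrounded by $R-1$ disjoint nested cycles. By (P1), a cycle of length $\ell$ encloses $O(\ell^2)$ faces. The number of enclosed faces therefore grows at least quadratically along the nested sequence, which gives $R=O(n)$.

So we can slit the complement of the given disk to obtain a second disk with $O(n)$ marked points. Its permutation $\tau'$ satisfies $\dim(\tau)+\dim(\tau')=k(n-k)+O(n)$. There are $e^{O(n\log n)}$ choices for $\tau$, $\tau'$, and the gluing, and each gives at most $N(\tau)N(\tau')$ graphs. Sum over the $\tau$ that violate the inequality, and apply Theorem~\ref{thm_main} to $\tau'$ and to $\pi_{k,n}$.
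\end{proof}

\section{The number of pseudoline arrangements}\label{sec_lines}
In this section, we prove Theorem~\ref{thm_lines}. View a matching $\tau$ as an involution. Replacing each crossing of an arrangement by an alternately colored square gives a reduced plabic graph for $\tau$, which we call a \defterm{double} of the arrangement. It determines the arrangement, since the edges outside the squares are exactly those shared by the two strands of one curve. It has $4\cross(\tau)$ interior vertices, so $\dim(\tau)=2\cross(\tau)+n$.

\begin{proof}[Proof of Theorem~\ref{thm_lines}]
We repeat the arguments above with $A$ in place of $N$, restricted to involutions, symmetric permutons, and centrally symmetric sets $K$. Doubles are reduced graphs, so Lemmas~\ref{lem_pos}, \ref{lem_beams}, and~\ref{lem_area} and the construction of height functions apply to them as stated. We draw the squares of a double so small that the curves along which we cut avoid them. Then restrictions of doubles are doubles. Replacing the arrangement in a disk preserves the matching and the number of crossings, so \eqref{eq_glue} holds for $A$. It remains to check that the four constructions we used can be carried out among arrangements.

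\emph{Continuity.} To exchange adjacent endpoints of two curves, add a crossing next to the boundary if the curves are disjoint, and smooth their crossing otherwise. In both cases the number of crossings changes exactly as $\cross(\tau)$ does, so the result is an arrangement. On the double, these operations attach two bridges or delete two opposite sides of a square. The fiber bound in Lemma~\ref{lem_swap} therefore applies to $d$ such exchanges.

Inserting or removing a curve with adjacent endpoints does not change $A$, and such curves take the place of fixed points. In the proof of Theorem~\ref{thm_cont}, we remove the $O(\delta t_j)$ surplus curves from each matching after moving their endpoints together, and then permute endpoints within the arcs. This uses $O(\delta t_j^2)$ exchanges, as before.

\emph{Rounding.} Suppose $h$ is admissible, $r$ is even, and $h_{\bar c}=-h_c$, where $\bar c=c+r/2$. For $c\le r/2$, draw the level curves $th_c\in\Z+\frac12$, after interpolating and perturbing as in Lemma~\ref{lem_round}. None is closed. Two curves from different families always cross with the same sign, so they cross at most once, and we obtain an arrangement.

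Label the faces so that crossing a curve of family $c$ in the direction of increasing $h_c$ adds $e_c-e_{\bar c}$. Around a crossing of families $a<b$, the labels in counterclockwise order have the form
\[
z+e_{\bar a}+e_{\bar b},\qquad z+e_a+e_{\bar b},\qquad z+e_a+e_b,\qquad z+e_{\bar a}+e_b .
\]
Give the inserted square the label $z+e_a+e_{\bar a}$. Since $a<b<\bar a<\bar b$, all four of its vertices are positive. This proves Lemma~\ref{lem_round} for doubles.

\emph{Sorted loops and dilation.} For a symmetric permuton, choose the matrix $(m_{pq})$ in the proof of Theorem~\ref{thm_limit} to be symmetric. Then $\pi_{tL}$ is an involution. In a double, the coordinates with indices $(p,q)$ and $(q,p)$ have constant sum outside the squares. Hence all the polygons $K_h(p)$ that occur are centrally symmetric. We dilate an arrangement by replacing each curve with $m$ parallel copies. If its boundary is $t_jL$, this changes its height function by $O(1/t_j)$, which suffices for Theorem~\ref{thm_var}.

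\emph{Symmetrization and the lens.} Steiner symmetrization preserves central symmetry. In the proof of Theorem~\ref{thm_iso}, choose a centrally symmetric approximating body and symmetric abscissas. Then $h^{(m)}_{\bar c}=-h^{(m)}_c$. In Proposition~\ref{prop_lens}, take $\kappa=1/2$ and $r$ even. Then $U(p,\theta+\pi)=-U(p,\theta)$, so again $h_{\bar c}=-h_c$.

We conclude that Theorem~\ref{thm_limit} holds for $A$, and that there is a constant $\gamma_A$ with $A(\tau)\le\gamma_A^{\dim(\tau)+o(n^2)}$ and $B_n=\gamma_A^{n^2+o(n^2)}$. Take $\beta=\gamma_A^2$. Knuth's lower bound shows that $\beta>1$.
\end{proof}

\section{Future Directions}\label{sec_future}
By Theorem~\ref{thm_var}, a random minimal membrane with sorted boundary $tL$ has a deterministic limit as soon as $\Ent$ has only one maximizer. The usual argument by strict concavity does not apply directly, since the set of possible gradients is not convex in general.

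\begin{question}
Does every sorted loop have a unique shape of maximum entropy?
\end{question}

For top cells, the first step would be to find the equality cases of Theorem~\ref{thm_iso}.

\begin{conjecture}
If $K$ has nonempty interior and $S(K)=\sigma\area(K)$, then $K$ is an ellipse.
\end{conjecture}

We expect that the lens of Proposition~\ref{prop_lens} describes a random reduced plabic graph for $\pi_{k,n}$, and that a random pseudoline arrangement is close to an arrangement of independent uniform great circles. For reduced words of the longest element, rather than their commutation classes, a great circle limit was conjectured by Angel, Holroyd, Romik, and Vir\'ag \cite{AHRV} and proved by Dauvergne \cite{Dau}.

Finally, Theorem~\ref{thm_lines} shows that the entropy per crossing of any family of matchings with $\Theta(n^2)$ crossings is a lower bound for $\log\beta$. It is therefore enough to find one good periodic pattern, with no loss from completing it to a full arrangement. This may help with the following problem.

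\begin{question}
What are the values of $\beta$ and of the two constants in Theorem~\ref{thm_main}?
\end{question}

\end{document}
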